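# Birch's theorem with exponentially fewer variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hardy–Littlewood asymptotic formula and the smooth Hasse principle for integral forms of large degree $d$ whose singular locus has codimension at least $1.975^d$. Earlier results for general forms of large degree need more than $2^d$ variables.

## 1. Introduction

Let $F\in\mathbb Z[x_1,\dots,x_n]$ be a form of degree $d$, and put $\sigma=\dim\{x\in\mathbb C^n:\nabla F(x)=0\}$. The *smooth Hasse principle* asserts that $F$ has a nonsingular rational zero whenever it has one over $\mathbb R$ and over every $\mathbb Q_p$. It is known under each of the following conditions.

| Source | Condition |
|---|---|
| Birch [1], 1962 | $n-\sigma>(d-1)2^d$ |
| Browning–Prendiville [4], 2017 | $n-\sigma\ge(d-\frac12\sqrt d)2^d$ |
| Diao–Wurzinger [6], September 2026 | $n-\sigma\ge(d-\sqrt d+O(1))2^d$ |
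| Diao–Wurzinger [7], November 2026 | $n-\sigma\ge2^{d+1}-3$ |

Over $\mathbb F_q(t)$, with $q$ large and characteristic greater than $d$, Hase-Liu [8] needs only $O(d^2)$ variables for smooth hypersurfaces. His cohomological argument is specific to function fields. Over $\mathbb Q$ the base $2$, which comes from repeated use of Cauchy's inequality, has stood since Birch's paper. We lower it.

**Theorem.** *Let $f\in\mathbb Z[x_1,\dots,x_n]$ have degree $d\ge10^5$ and leading form $F$. Suppose that*
$$n-\sigma\ge1500\,d^4\,2^{54d/55}.$$
*Then for every real-valued $w\in C_c^\infty(\mathbb R^n)$,*
$$\sum_{x\in\mathbb Z^n,\ f(x)=0}w(x/P)=\mathfrak S\,\mathfrak J\,P^{n-d}+O_{f,w}(P^{n-d-1/3}).$$
*Here $\mathfrak S$ and $\mathfrak J$ are the usual singular series and singular integral, and both converge absolutely. If $f$ has a nonsingular zero in every $\mathbb Z_p^n$, then $\mathfrak S>0$. If $w\ge0$ and $w$ is positive at a nonsingular real zero of $F$, then $\mathfrak J>0$.*

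Note that $2^{54/55}=1.97495\ldots$.

**Corollary.** *There is an absolute constant $C$ such that every integral form of degree $d\ge2$ with $n-\sigma\ge C\cdot1.975^d$ satisfies the smooth Hasse principle. For forms satisfying the hypotheses of the Theorem, the smooth locus of the projective hypersurface also satisfies weak approximation.*

The Theorem improves on [7] for every $d\ge10^5$, by a factor growing exponentially with $d$. We have not optimised the threshold $10^5$, and we claim nothing new below it.

### The method

We start from Marmon's idea [11] of iterating Heath-Brown's $q$-analogue of van der Corput's method [9]. Each differencing step removes one factor of the modulus. One then controls the singular loci of the differenced forms and applies Deligne's bound. Marmon used two steps to obtain upper bounds for integral points. Diao and Wurzinger [7] brought such dilated differences into the circle method and combined them with a second moment estimate for the exceptional frequencies. Section 4 uses versions of both of their devices.

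We difference at most $d-b$ times, where $b\approx d/55$. This handles every minor arc frequency outside a set of measure $O(P^{2b-d})$. We show that each remaining frequency is close to a fraction whose denominator is at most $P^{2b}$ and has a large prime factor.

The main new step, in Sections 5 and 6, saves a factor $P^{2b+1}$ at these frequencies. We shift along a lattice of rank about $0.14d$, take a high moment as in Vinogradov's method, and match power sums as in Tarry's problem. This lowers the degree by about $0.51d$ at once, at a cost of less than $2^{0.489d}$ for large $d$. Ordinary differencing would cost $2^{0.51d}$.

## 2. Notation and standard tools

Put $N=n-\sigma$. By Bertini's theorem, after a change of variables in $\mathrm{GL}_n(\mathbb Z)$ we may assume that
$$F_0(y)=F(y_1,\dots,y_N,0,\dots,0)$$
is nonsingular. Set
$$b=\lfloor d/55\rfloor,\qquad m=2b,\qquad K=m+2,\qquad L=d-m-1,$$
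$$r=\lfloor0.14d\rfloor,\qquad j=\lfloor0.51d\rfloor,\qquad s=d\binom{r+j}{r}.$$
We shall need the inequalities
$$K\le r/2,\qquad \binom{r-K+L}{r-K+1}>r^2s,\tag{1}$$
$$N\ge700d^3(d+1)2^{d-b},\qquad N\ge200d^3sK2^{d-j}.\tag{2}$$

To check them, let $\Lambda(x,y)=(x+y)\log_2(x+y)-x\log_2x-y\log_2y$. This function is increasing in each variable and homogeneous of degree one, and
$$\frac{2^{\Lambda(x,y)}}{x+y+1}\le\binom{x+y}{x}\le2^{\Lambda(x,y)}.$$
One computes $\Lambda(0.14,0.51)<0.4886$ and $\Lambda(0.1036,0.9636)>0.4905$. In particular $s\le d\,2^{0.4886d}$.

For $d\ge10^5$ we have $r-K+1\ge0.1036d$, $L-1\ge0.9636d$ and $2^{0.0019d}>2d^4$. These give (1). The right sides in (2) are at most $1400d^3(d+1)2^{54d/55}$ and $400d^52^{0.9786d}$ respectively, so (2) follows from the hypothesis of the Theorem.

Throughout, $P$ is large and
$$H=P^{1/(100d^2)},\qquad Q=P/H^2,\qquad T=\lfloor Q\rfloor.$$
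Thus $H^d\le P^{1/100}$. The number $A$ is arbitrarily large and $\varepsilon>0$ is arbitrarily small. Implied constants may depend on $f,w,A,\varepsilon$, but never on $P$, frequencies, moduli or shifts.

We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the distance to the nearest integer vector. The symbols $\mathbb E$ and $\Pr$ denote averages and proportions over integer points. Put $e(x)=e^{2\pi ix}$, $\Delta_hg(x)=g(x+h)-g(x)$ and $\partial_h=h\cdot\nabla$.

A *weight* is a smooth function $\psi:\mathbb R^n\to\mathbb C$, supported in $|\xi|\ll1$, whose derivatives of each fixed order (including order zero) are $O(1)$. Put
$$\mathcal S(\psi,g)=P^{-n}\sum_{x\in\mathbb Z^n}\psi(x/P)e(g(x)),\qquad S(\alpha)=\mathcal S(w,\alpha f).$$

Call an integer *usable* if it is a prime exceeding $H$ or lies in $(H^{1/2},H]$. Every integer $q>H$ has a usable divisor. Indeed, take a prime factor exceeding $H^{1/2}$ if there is one. Otherwise multiply prime factors of $q$ until the product first exceeds $H^{1/2}$.

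We use the following standard facts.

**(T1) Differencing.** If $q_i\in\mathbb N$, $H_i\ge1$ and $q_iH_i\le P$, then
$$|\mathcal S(\psi,g)|^{2^k}\ll\mathbb E_{|h_1|<H_1,\dots,|h_k|<H_k}\big|\mathcal S(\psi_h,\Delta_{q_1h_1}\cdots\Delta_{q_kh_k}g)\big|$$
for certain weights $\psi_h$. For $k=1$, average over shifts in $q_1\{1,\dots,\lfloor H_1\rfloor\}^n$ and apply Cauchy's inequality. Then iterate.

**(T2) Poisson summation.** Let $\psi$ be a weight and $\varphi$ a real polynomial of degree at most $d$ with coefficients $O(1)$. Let $\chi$ be periodic modulo $q$ with $|\chi|\le1$. If $q(1+|\kappa|)\le P/H$, then
$$P^{-n}\sum_x\psi(x/P)e(\kappa\varphi(x/P))\chi(x)=\mathbb E_{x\bmod q}\chi(x)\int\psi\,e(\kappa\varphi)+O(P^{-A}).$$
Also $\mathcal S(\psi,\theta\cdot x)\ll P^{-A}$ if $\|\theta\|\ge H/P$.

**(T3) Non-stationary phase.** For such $\psi,\varphi$ and $|\kappa|\ge1$,
$$\int\psi\,e(\kappa\varphi)\ll|\kappa|^{-A}+\operatorname{meas}\{\xi\in\operatorname{supp}\psi:|\nabla\varphi(\xi)|\le|\kappa|^{-1/3}\}.$$
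To see this, insert a smooth cutoff in $|\kappa|^{1/3}\nabla\varphi$. On the complementary part, each integration by parts gains $|\kappa|^{-1/3}$.

**(T4) Points in boxes** [11, Proposition 3.1]. Suppose a variety of dimension $D$ over $\mathbb F_p$ is defined by $O(1)$ equations of degree $O(1)$ in $O(1)$ variables. In any cube of side $X$ with $1\le X\ll p$, only $O(X^D)$ integer points reduce into it.

**(T5) The Deligne–Katz bound** [10, Theorem 4]. Let $p>d$, and let $g\in\mathbb F_p[x_1,\dots,x_n]$ have degree between $2$ and $d$ and leading form $g^*$. If $\nabla g^*=0$ defines an affine variety of dimension $D$, then $\mathbb E_{x\bmod p}\,e(g(x)/p)\ll p^{-(n-D)/2}$.

**(T6) Davenport's shrinking lemma** [5, Lemma 12.6]. Let $U$ be a real symmetric $n\times n$ matrix. If $2<Y\le X$ and $0<\delta\le1/X$, then
$$\Pr_{|h|<X}(\|Uh\|<\delta)\ll_n\Pr_{|h|<Y}(\|Uh\|<\delta Y/X).$$

**(T7) Bilinear sums.** If $(a,q)=1$, $|\alpha-a/q|\le q^{-2}$ and $|c_l|,|c'_l|\le1$, then
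$$\sum_{l\le X}\sum_{l'\le Y}c_lc'_{l'}e(\alpha ll')\ll XY\Big(\frac1q+\frac1X+\frac1Y+\frac q{XY}\Big)^{1/2}\log2q.$$
This follows from Cauchy's inequality and the bound $\sum_{|l|\le X}\min(Y,\|\alpha l\|^{-1})\ll(X/q+1)(Y+q\log2q)$.

## 3. Small values of gradient maps

We need sublevel estimates whose exponents lose only a power of $d$. We obtain them from an interpolation determinant, in the spirit of Bombieri and Pila [2].

**Lemma 1.** *Let $\mathcal O$ be $[-1,1]$ or $\mathbb Z_p$, with its usual absolute value and uniform probability measure. For $i\le N$, let $\Psi_i$ be $\partial F_0/\partial y_i$ plus any polynomial of degree less than $d-1$, over $\mathbb R$ or $\mathbb Q_p$ respectively. For $0<\delta\le1$, the set*
$$\mathcal A=\{y\in\mathcal O^N:\max_i|\Psi_i(y)|\le\delta\}$$
*has measure $\mu\ll\delta^{N/d}$. The constant depends only on $F_0$.*

*Proof.* Assume $\mu>0$. The partial derivatives of $F_0$ form a homogeneous regular sequence. So $\mathbb Q[y]$ is a free module over $\mathbb Q[\nabla F_0]$, with a finite basis of monomials $\omega_i$, of degrees at most $B$, say.

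Fix a large integer $D$. Let $R$ be the number of $I\in\mathbb Z_{\ge0}^N$ with $|I|\le D$, where for multi-indices $|I|$ denotes the sum of the entries. For each $i$ we have $\sum_{|I|\le D}I_i=RD/(N+1)$. Given $R$ points of $\mathcal A$, let $\Delta$ be the determinant of the monomials $y^I$, $|I|\le D$, evaluated at those points.

*Upper bound.* The polynomials $\omega_i\Psi^J$ with $\deg\omega_i+(d-1)|J|\le D$ form another basis of the polynomials of degree at most $D$. The change of basis is block triangular by degree, so its determinant is a nonzero integer depending only on $F_0$ and $D$. The two bases have the same multiset of degrees. Hence, summing over the new basis,
$$(d-1)\sum|J|\ge R\Big(\frac{DN}{N+1}-B\Big).$$
Since $|\omega_i\Psi^J|\le\delta^{|J|}$ on $\mathcal A$, we get
$$|\Delta|\ll\delta^{R(DN/(N+1)-B)/(d-1)}.\tag{3}$$

*Lower bound.* If a function $0\le\phi\le1$ on a probability space has mean $\mu'$, dyadic pigeonholing gives $a\in(0,1]$ with $a\operatorname{meas}\{\phi\ge a\}\gg(\mu')^{1+\varepsilon}$. Apply this to fibre measures, one coordinate at a time, starting with the last. We obtain sets $\mathcal A_i\subset\mathcal O^i$ and numbers $a_i>0$ with these properties:

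- $\mathcal A_N=\mathcal A$, and $\mathcal A_0$ is a point;
- the fibre of $\mathcal A_i$ over each point of $\mathcal A_{i-1}$ has measure at least $a_i$;
- $a_1\cdots a_N\gg\mu^{1+\varepsilon}$.

A subset of $\mathcal O$ of measure at least $a$ contains $D+1$ points at mutual distances at least $a/(D+1)$, by a greedy choice. So we can successively choose numbers $z(I_1,\dots,I_i)$, for $0\le I_1,\dots,I_i\le D$, such that
$$y_I=\big(z(I_1),z(I_1,I_2),\dots,z(I_1,\dots,I_N)\big)\in\mathcal A,$$
and such that changing the last argument of $z(I_1,\dots,I_i)$ changes its value by $\gg a_i$.

Use the points $y_I$ with $|I|\le D$. The polynomial
$$\pi_I(y)=\prod_{i\le N}\ \prod_{0\le k<I_i}\big(y_i-z(I_1,\dots,I_{i-1},k)\big)$$
equals $y^I$ plus terms of lower degree. It vanishes at $y_{I'}$ whenever $I'$ precedes $I$ lexicographically. Therefore
$$|\Delta|=\prod_I|\pi_I(y_I)|\gg(a_1\cdots a_N)^{RD/(N+1)}.$$
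Comparison with (3) gives $\mu^{1+\varepsilon}\ll\delta^{(N-B(N+1)/D)/(d-1)}$. Take $D$ large and $\varepsilon$ small. ∎

We combine this with Birch's device of restricting to a diagonal. Let $\Phi:(\mathbb A^n)^l\to\mathbb A^n$, with $l\le2d$, be a polynomial map of degree at most $d-1$, and let $\Phi^*$ be its part of degree $d-1$. We say that $\Phi$ has *symbol* $\gamma$ if $\gamma$ is a polynomial and
$$\Phi^*(c_1y,\dots,c_ly)=\gamma(c_1,\dots,c_l)\nabla F(y)$$
identically. We call $\Phi$ *primitive at $p$* if $\Phi$ and $\gamma$ have integer coefficients and some coefficient of $\gamma$ divides $d!$ in $\mathbb Z_p$.

**Lemma 2.** *Let $\Phi$ have symbol $\gamma$. In (b), (c) and (d), assume that $\Phi=\Phi^*$.*

(a) *If $\Phi$ is primitive at $p$, then $\Pr_{z\bmod p^\nu}(p^\nu\mid\Phi(z))\ll p^{-\nu N/d}$, uniformly in $p$ and $\nu$.*

(b) *Suppose that $\Phi$ has real coefficients $O(1)$ and that some coefficient of $\gamma$ has modulus $\gg1$. Then $\{|z|\ll1:|\Phi(z)|\ll1/H\}$ has measure $O(H^{-N/d})$. The same holds if some or all coordinates are restricted to $H^{-1}\mathbb Z$, with each point of $H^{-1}\mathbb Z$ given mass $1/H$.*

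(c) *If $p$ is large in terms of $F$ and $\Phi$ is primitive at $p$, then $\Phi=0$ has codimension at least $N$ over $\overline{\mathbb F}_p$.*

(d) *If $q>H$ and $\Phi$ is primitive at every prime dividing $q$, then $\Pr_{|z|<H}(q\mid\Phi(z))\ll H^{-N/(3d)}$.*

*Proof.* For (a) and (b), Lagrange interpolation gives $c\in\{0,\dots,d-1\}^l$ with $|\gamma(c)|\gg1$ in the relevant absolute value, uniformly in $p$. For each $z$, Lemma 1 applies to the first $N$ components of
$$y\mapsto\gamma(c)^{-1}\Phi\big(z+(c_1y,\dots,c_ly)\big),\qquad y\in\mathcal O^N\times\{0\}.$$
Integrate over $z$, using an enlarged box in the real case. The discrete version of (b) follows because moving $z$ by $O(1/H)$ changes $\Phi$ by $O(1/H)$.

For (c), choose $c\in\overline{\mathbb F}_p^{\,l}$ with $\gamma(c)\ne0$. Since $F_0$ is nonsingular modulo $p$, the cone $\Phi=0$ meets the $N$-dimensional space $\{(c_1y,\dots,c_ly):y\in\mathbb A^N\times\{0\}\}$ only at the origin.

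For (d), take a usable divisor $q_0$ of $q$. If $q_0>H$, apply (c) and (T4). Otherwise each residue class modulo $q_0$ occurs with at most a bounded multiple of its uniform probability. Then (a) and the Chinese remainder theorem give the bound $O(q_0^{-N/d+\varepsilon})$, and $q_0>H^{1/2}$. ∎

## 4. Iterated $q$-differencing

Let $0\le k\le d-2$ and $q_1,\dots,q_k\in\mathbb N$. Every monomial of $\Delta_{v_1}\cdots\Delta_{v_k}f(x)$ has positive degree in each vector $v_i$. Hence
$$G_h(x)=(q_1\cdots q_k)^{-1}\Delta_{q_1h_1}\cdots\Delta_{q_kh_k}f(x)$$
lies in $\mathbb Z[x,h]$. Its degree in $x$ is at most $d-k$, and its part of that degree is $\partial_{h_1}\cdots\partial_{h_k}F$.

Regard $\nabla G_h(x)$ and
$$\Phi_k(x,h)=\nabla\partial_{h_1}\cdots\partial_{h_k}F(x)$$
as maps in $(x,h)$. Their symbols are, respectively,
$$\frac{\Delta_{q_1c_1}\cdots\Delta_{q_kc_k}(c_0^{d-1})}{q_1\cdots q_k}\qquad\text{and}\qquad\frac{(d-1)!}{(d-1-k)!}\,c_0^{d-1-k}c_1\cdots c_k,$$
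where the differences act on $c_0$. The second symbol is a term of the first, so both maps are primitive at every prime.

**Lemma 3.** *Put $C_h(a,q)=\mathbb E_{x\bmod q}\,e(aG_h(x)/q)$, where $(a,q)=1$. Then*
$$\mathbb E_{h\bmod q}|C_h(a,q)|\ll q^{-2N/(7d)}.$$
*If $q$ is usable, then $\mathbb E_{|h|<H}|C_h(a,q)|\ll H^{-N/(7d)}$.*

*Proof.* First let $q=p$ be prime. We may assume that $p$ is large. Call $h$ bad if the cone $\{x:\Phi_k(x,h)=0\}$ has dimension at least $n-N/2$. By semicontinuity of fibre dimension along the section $x=0$, the bad $h$ form a closed subset of $\mathbb A^{kn}_{\mathbb Z}$. They are therefore defined by equations independent of $p$.

By Lemma 2(c), the bad locus has codimension at least $N/2$ over $\overline{\mathbb F}_p$, or is empty. For all other $h$, (T5) gives $C_h(a,p)\ll p^{-N/4}$. By (T4), the complete average is $O(p^{-N/4})$. If $p>H$, the average over $|h|<H$ is likewise $O(H^{-N/4})$.

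Next let $q=p^\nu$ with $\nu\ge2$. Averaging over shifts of $x$ by multiples of $p^{\lceil\nu/2\rceil}$ gives
$$|C_h(a,p^\nu)|\le\Pr_x\big(p^{\lfloor\nu/2\rfloor}\mid\nabla G_h(x)\big).$$
By Lemma 2(a), the average over $h$ is $O(p^{-\nu N/(3d)})$.

The Chinese remainder theorem now gives $O(q^{-N/(3d)+\varepsilon})$ for general $q$, which proves the first assertion. That in turn implies the second when $H^{1/2}<q\le H$. ∎

**Proposition 4.** *Let $k\le d-b$, let $q_1,\dots,q_k\le Q$ be positive integers, and let $\theta\equiv\alpha q_1\cdots q_k\pmod1$. Suppose that one of the following holds:*

(i) $P^{1/4}\le P^{d-k}|\theta|\le P^{3/4}$;

(ii) *$\theta=a/q_0+\beta_0$, where $(a,q_0)=1$, $q_0\le Q$ is usable and $|\beta_0|\le P^{k-d-1/2}$.*

*Then $S(\alpha)\ll P^{-d-1}$.*

*Proof.* By (T1),
$$|S(\alpha)|^{2^k}\ll\mathbb E_{|h|<H}|\mathcal S(\psi_h,\theta G_h)|.\tag{4}$$
Since $|q_ih_i|\le P/H$, expanding in monomials shows that, coefficient by coefficient,
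$$\varphi_h(\xi):=H^{-k}P^{k-d}G_h(P\xi)=\partial_{h_1/H}\cdots\partial_{h_k/H}F(\xi)+O(1/H).$$

In case (i), the number $\kappa=\theta P^{d-k}H^k$ satisfies $P^{1/4}\le|\kappa|\le P^{4/5}$. By (T2) and (T3),
$$\mathcal S(\psi_h,\theta G_h)\ll P^{-A}+\operatorname{meas}\{|\xi|\ll1:|\Phi_k(\xi,h/H)|\ll1/H\}.$$
By Lemma 2(b), the right side of (4) is $O(H^{-N/d})$.

In case (ii) we have $|\beta_0|P^{d-k}H^k\le1$. So (T2) gives $\mathcal S(\psi_h,\theta G_h)\ll|C_h(a,q_0)|+P^{-A}$. By Lemma 3, the right side of (4) is $O(H^{-N/(7d)})$.

In both cases $S(\alpha)\ll P^{-N/(700d^32^k)}$, and (2) completes the proof. ∎

Let $\mathfrak E$ be the set of $\alpha\in\mathbb R/\mathbb Z$ for which condition (i) cannot be satisfied with $k=d-b$.

**Lemma 5.** *We have $\operatorname{meas}\mathfrak E\ll P^{m-d}$. Every $\alpha\in\mathfrak E$ can be written as*
$$\alpha=a/q+\beta,\qquad(a,q)=1,\qquad q\le P^m,\qquad q|\beta|\le P^{m-d}.\tag{5}$$

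*Proof.* Put $k=d-b$, $V=P^{b-1/2}$, $V'=P^{b-2/5}$ and $X=T^k\gg P^{k-1/50}$. Fix a smooth function $\rho\ge0$ supported in $[1,2]$ with integral $1$. The function
$$R(\alpha)=\frac VX\sum_{q_1,\dots,q_k\le T}\ \sum_{l\in\mathbb Z}\rho\big(V(\alpha q_1\cdots q_k+l)\big)$$
vanishes on $\mathfrak E$. By Poisson summation,
$$R(\alpha)-1=\frac1X\sum_{0<|v|\le V'}\hat\rho(v/V)\sum_{q_1,\dots,q_k\le T}e(\alpha vq_1\cdots q_k)+O(P^{-A}).\tag{6}$$
There are $O(V'X)$ frequencies in this sum. By the divisor bound, each has coefficient $O(P^\varepsilon/X)$. Parseval's identity gives
$$\operatorname{meas}\mathfrak E\le\int_0^1|R-1|^2\ll P^{2\varepsilon}V'/X\ll P^{m-d}.$$

By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\le P^{d-m}$ and $|q\alpha-a|\le P^{m-d}$. Suppose that $q>P^m$. For each sign of $v$ in (6), group $|v|$ and the first $\lfloor k/2\rfloor$ factors $q_i$ into one variable, and the remaining factors into another. Both ranges exceed $P^m$, and their product is $V'X$. By (T7) and the divisor bound,
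$$R(\alpha)-1\ll P^\varepsilon V'\Big(P^{-m}+\frac{P^{d-m}}{V'X}\Big)^{1/2}\ll P^{-1/10}.$$
Thus $\alpha\notin\mathfrak E$. ∎

Define the major arcs by
$$\mathfrak M=\{a/q+\beta:\ q\le H,\ (a,q)=1,\ |\beta|\le P^{1/2-d}\}.$$

**Lemma 6.** *If $\alpha\notin\mathfrak M$ satisfies (5) and $q$ has no prime factor exceeding $Q$, then $S(\alpha)\ll P^{-d-1}$.*

*Proof.* Suppose first that $q>H$, and take a usable divisor $q_0$. Then $q_0\le Q$. Start with the prime factorisation of $q/q_0$, and merge two factors whenever their product is at most $Q$. At the end, all but at most one of the factors exceed $Q^{1/2}\ge P^{2/5}$. Padding with ones, we obtain $q/q_0=q_1\cdots q_{3m}$ with every $q_i\le Q$. Since $|\beta q/q_0|\le P^{m-d}$, Proposition 4(ii) applies with $k=3m$.

Now suppose that $q\le H$, so that $|\beta|>P^{1/2-d}$. Let $q_1\in(Q/2,Q]$ be a multiple of $q$. For any further multipliers we may then take $\theta=\beta q_1\cdots q_k$. Put $Y=P^{d-k}|\theta|$. For $k=1$ we have $P^{1/4}\le Y\le P^m$, and appending a multiplier $q_i$ multiplies $Y$ by $q_i/P$.

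Append ones for as long as $Y\ge P^{3/2}$. If then $Y>P^{3/4}$, append $\lceil P^{3/2}/Y\rceil\le Q$, which moves $Y$ into $[P^{1/2},2P^{1/2}]$. Now Proposition 4(i) applies with some $k\le m+1$. ∎

## 5. A mean value estimate modulo a prime

For $t_1,\dots,t_{2s}\in\{1,\dots,T\}^r$ and $I\in\mathbb Z_{\ge0}^r$, put
$$\lambda_I=t_1^I+\dots+t_s^I-t_{s+1}^I-\dots-t_{2s}^I.\tag{7}$$

**Lemma 7.** *Let $p>\max(T,d)$ be prime. The number of tuples $(t_1,\dots,t_{2s})$ with $p\mid\lambda_I$ for all $|I|\le L$ is $O(T^{2s(r-K)})$.*

*Proof.* Let $\mathcal V$ be the space of polynomials of degree at most $L$ in $r$ variables over $\mathbb F_p$.

*Claim. Let $\mathcal W\subset\mathcal V$ be a subspace of codimension at most $rs$. Then the variety $Y_{\mathcal W}$ on which all Jacobian determinants of $r$ elements of $\mathcal W$ vanish has dimension at most $r-K$.*

Fix a graded monomial order. All but at most $rs$ monomials of degree at most $L$ are leading monomials of elements of $\mathcal W$. Take any set of $r-K+1$ variables. There are $\binom{r-K+L}{r-K+1}$ exponents $J$ supported on these variables with $|J|\le L-1$.

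Let $e_1,\dots,e_r$ be the standard basis. Each missing monomial has the form $t^{J+e_i}$ for at most $r$ values of $J$. So by (1) there is a $J$ such that $t^{J+e_1},\dots,t^{J+e_r}$ are the leading terms of some $g_1,\dots,g_r\in\mathcal W$.

By multilinearity, the Jacobian determinant of $g_1,\dots,g_r$ has leading term
$$\det(J+e_1,\dots,J+e_r)\,t^{rJ}=(1+|J|)\,t^{rJ}.$$
The coefficient is nonzero because $p>d$. Thus the initial ideal of the ideal defining $Y_{\mathcal W}$ contains a monomial in any prescribed $r-K+1$ variables. Its zero set is therefore a union of coordinate subspaces of dimension at most $r-K$. Passing to the initial ideal preserves dimension, so the claim follows.

Now consider a solution. Call $G\subset\{1,\dots,2s\}$ *free* if the $r|G|$ coordinates of the map $g\mapsto(\nabla g(t_i))_{i\in G}$ are linearly independent functionals on $\mathcal V$. Choose a free set $G_1$ of largest size. Then choose a maximal free subset $G_2$ of its complement. We have $|G_2|\le|G_1|$, and hence $|G_2|\le s$. There are $O(1)$ possible pairs $(G_1,G_2)$, so we fix one and count in three stages.

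First, the points $t_i$ with $i\in G_2$ can be chosen in at most $T^{r|G_2|}$ ways. They determine the space
$$\mathcal W=\{g\in\mathcal V:\nabla g(t_i)=0\text{ for all }i\in G_2\},$$
which has codimension at most $rs$.

Second, let $i\notin G_1\cup G_2$. Since $G_2\cup\{i\}$ is not free, the derivative at $t_i$ in some nonzero direction vanishes on $\mathcal W$. Hence $t_i\in Y_{\mathcal W}$. By the claim and (T4), there are $O(T^{r-K})$ choices for $t_i$.

Third, view the congruences as equations in $(t_i)_{i\in G_1}$. Since $G_1$ is free, their Jacobian matrix has full column rank at our solution, which is therefore isolated. Bézout's inequality leaves $O(1)$ choices.

The total exponent of $T$ is
$$r|G_2|+(r-K)(2s-|G_1|-|G_2|)=2s(r-K)+K|G_2|-(r-K)|G_1|.$$
This is at most $2s(r-K)$, because $K\le r/2$ and $|G_2|\le|G_1|$. ∎

## 6. Denominators with a large prime factor

Throughout this section $\alpha$ satisfies (5), and $q$ has a prime factor $p>Q$.

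For $u=(u_1,\dots,u_r)\in(\mathbb Z^n)^r$ and $t\in\mathbb Z^r$, let $t\cdot u$ be the linear combination of the $u_i$ with coefficient vector $t$. Expand
$$f(x+t\cdot u)=\sum_{|I|\le d}t^If_I(x,u),$$
and define $F_I$ from $F$ in the same way. The integer polynomial $f_I$ is homogeneous of degree $|I|$ in $u$. Its degree in $x$ is at most $d-|I|$, and its part of that degree is $F_I$.

**Lemma 8.** *Let $\lambda_I\ll P^{|I|}$ be integers. Suppose that $\lambda_I=0$ for all $|I|\le j$, and that $p\nmid\lambda_I$ for some $|I|\le L$. Then, for any weights $\psi_u$,*
$$\mathbb E_{|u|<H}\Big|\mathcal S\Big(\psi_u,\ \alpha\sum_I\lambda_If_I(\cdot,u)\Big)\Big|\ll H^{-N/(d2^{d-j})}.$$

*Proof.* Call the left side $\Sigma$.

*Step 1: choosing a degree.* For $m+1\le\nu\le d-j$, put
$$g_\nu=\gcd\big(q,\ \lambda_I:|I|\le d-\nu\big),\qquad M_\nu=q/g_\nu,$$
$$E_\nu=\max\Big(1,\ \max_{|I|\le d-\nu}|\beta\lambda_I|P^{d-|I|}\Big).$$
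Then $M_{\nu+1}\mid M_\nu$ and $E_{\nu+1}\le E_\nu$. By hypothesis $M_{d-j}=E_{d-j}=1$ and $p\mid M_{m+1}$. Since $p>H^{3d^2}=P^{3/100}$, there is a $\nu$ with $m+1\le\nu\le d-j-1$ and
$$M_\nu E_\nu>H^{3d}M_{\nu+1}E_{\nu+1}.\tag{8}$$
Take the largest such $\nu$, and write $M=M_{\nu+1}$ and $E=E_{\nu+1}$. By maximality, $ME\le P^{3/100}$.

*Step 2: differencing.* We use one dilated shift to remove the terms of degree above $\nu$, a device of Browning and Heath-Brown [3]. Apply (T1) with shifts $Mh_1,h_2,\dots,h_{\nu-1}$, where
$$|h_1|<H_1:=\frac P{MEH^d},\qquad|h_2|,\dots,|h_{\nu-1}|<P.$$

Consider a term with $|I|<d-\nu$. We have $q\mid M\lambda_I$ and $M\mid\Delta_{Mh_1}f_I$. So after differencing, the part $a/q$ of $\alpha$ contributes an integer. The polynomial $\beta\lambda_If_I(P\xi,u)$ in $\xi$ has coefficients $O(EH^d)$. Its difference with step $Mh_1/P$ has coefficients $O(1)$, and so do the later differences. These terms can therefore be absorbed into the weight.

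The terms with $|I|>d-\nu$ become constant in $x$. Those with $|I|=d-\nu$ contribute a constant plus $\alpha M\,x\cdot\Phi(u,h)$, where
$$\Phi(u,h)=\sum_{|I|=d-\nu}\lambda_I\nabla\partial_{h_1}\cdots\partial_{h_{\nu-1}}F_I(\cdot,u).$$
By Hölder's inequality, (T1) and (T2),
$$\Sigma^{2^{\nu-1}}\ll P^{-A}+\Pr_{u,h}\big(\|\alpha M\Phi(u,h)\|<H/P\big).$$

The map $\Phi$ is homogeneous of degree $d-1$ in $(u,h)$. The vector multiplying $\lambda_I$ is the coefficient of $\tau_1\cdots\tau_{\nu-1}t^I$ in $(\nabla F)(\tau\cdot h+t\cdot u)$. Substituting $u_i=c_iy$ and $h_i=c_i'y$ shows that $\Phi$ has symbol
$$c_1'\cdots c_{\nu-1}'\sum_{|I|=d-\nu}\frac{(d-1)!}{I!}\lambda_Ic^I.\tag{9}$$

*Step 3: shrinking.* As a function of any one $h_i$, the map $\Phi$ is linear with a symmetric matrix. Apply (T6) to $h_1$ with $X=H_1$ and $Y=H$. This is allowed because $H_1H/P\le1$, and it replaces $H/P$ by $MEH^{d+2}P^{-2}\le1/P$. We may then apply (T6) to each other $h_i$ with $X=P$ and $Y=H$. The result is
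$$\Sigma^{2^{\nu-1}}\ll P^{-A}+\Pr_{|u|,|h|<H}\big(\|\alpha M\Phi(u,h)\|<MEH^{2d}P^{-\nu}\big).$$

Since $\nu\ge m+1$, (5) gives $MEH^{2d}P^{-\nu}\le P^{-9/10}/q$ and
$$|\beta M\Phi(u,h)|\ll q^{-1}P^{m-d}\cdot MP^{d-\nu}H^d\le P^{-9/10}/q.$$
So the event above forces $\|aM\Phi/q\|<1/q$. It follows that
$$g_{\nu+1}\mid\Phi(u,h)\qquad\text{and}\qquad|\beta\Phi(u,h)|<EH^{2d}P^{-\nu}.\tag{10}$$

*Step 4: the probability of (10).* By (8), either $M_\nu/M>H$ or $E_\nu/E>H^{2d}$.

In the first case put $q'=M_\nu/M=g_{\nu+1}/g_\nu$. By the definition of $g_\nu$, no prime factor of $q'$ divides all the integers $\lambda_I/g_\nu$ with $|I|=d-\nu$. By (9), the map $\Phi/g_\nu$ is primitive at each such prime. By (10), its value at $(u,h)$ is divisible by $q'$. Lemma 2(d) bounds the probability by $O(H^{-N/(3d)})$.

In the second case $E_\nu=|\beta|\lambda^*P^\nu$, where $\lambda^*=\max_{|I|=d-\nu}|\lambda_I|$. Then (10) gives $|\Phi(u,h)|<\lambda^*$, and so
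$$|\Phi(u/H,h/H)|/\lambda^*<1/H.$$
By (9), Lemma 2(b) applies to $\Phi/\lambda^*$. It bounds the probability by $O(H^{-N/d})$.

Hence $\Sigma\ll H^{-N/(3d2^{\nu-1})}$. Since $\nu-1\le d-j-2$, the lemma follows. ∎

**Proposition 9.** *If $\alpha$ satisfies (5) and $q$ has a prime factor $p>Q$, then $S(\alpha)\ll P^{-m-1}$.*

*Proof.* Write $Z(x)=w(x/P)e(\alpha f(x))$. For every $|u|<H$,
$$S(\alpha)=P^{-n}\sum_xT^{-r}\sum_{t\in\{1,\dots,T\}^r}Z(x+t\cdot u).$$
Only $|x|\ll P$ contribute. By Hölder's inequality,
$$|S(\alpha)|^{2s}\ll T^{-2rs}\,\mathbb E_{|u|<H}\,P^{-n}\sum_x\Big|\sum_{t_1,\dots,t_s}\prod_{i=1}^sZ(x+t_i\cdot u)\Big|^2.$$

Partition the tuples $(t_1,\dots,t_s)$ according to their power sums $\sum_it_i^I$ for $|I|\le j$. The number of classes is $O\big(T^{j\binom{r+j}r}\big)=O(T^s)$. Apply Cauchy's inequality over the classes and expand the square. With $\lambda_I$ as in (7), we obtain
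$$|S(\alpha)|^{2s}\ll T^{s-2rs}\sum_{\substack{t_1,\dots,t_{2s}\\ \lambda_I=0\ (|I|\le j)}}\mathbb E_{|u|<H}\Big|\mathcal S\Big(\psi_{t,u},\ \alpha\sum_I\lambda_If_I(\cdot,u)\Big)\Big|,$$
where $\psi_{t,u}(\xi)=\prod_{i\le2s}w(\xi+t_i\cdot u/P)$ is a weight.

For tuples with $p\mid\lambda_I$ for all $|I|\le L$, use Lemma 7 and the trivial bound $\mathcal S\ll1$. For all other tuples use Lemma 8. This gives
$$|S(\alpha)|^{2s}\ll T^s\Big(T^{-2sK}+P^{-N/(100d^32^{d-j})}\Big)\ll T^{s-2sK},$$
by (2). Therefore $S(\alpha)\ll T^{-m-3/2}\ll P^{-m-1}$. ∎

## 7. Proofs of the Theorem and Corollary

The sum in the Theorem equals $P^n\int_0^1S(\alpha)\,d\alpha$.

**Minor arcs.** Outside $\mathfrak E$ we have $S(\alpha)\ll P^{-d-1}$, by Proposition 4. On $\mathfrak E\setminus\mathfrak M$ we have $S(\alpha)\ll P^{-m-1}$, by Lemmas 5 and 6 and Proposition 9. Since $\operatorname{meas}\mathfrak E\ll P^{m-d}$,
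$$\int_{(\mathbb R/\mathbb Z)\setminus\mathfrak M}|S(\alpha)|\,d\alpha\ll P^{-d-1}.\tag{11}$$

**Major arcs.** Put $C(a,q)=\mathbb E_{x\bmod q}\,e(af(x)/q)$ and
$$I_P(\kappa)=\int w(\xi)e\big(\kappa P^{-d}f(P\xi)\big)\,d\xi,\qquad I(\kappa)=\int w(\xi)e(\kappa F(\xi))\,d\xi.$$
Define
$$\mathfrak S=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\(a,q)=1}}C(a,q),\qquad\mathfrak J=\int_{\mathbb R}I(\kappa)\,d\kappa.$$
The arcs of $\mathfrak M$ are disjoint, and on them (T2) gives
$$S(a/q+\beta)=C(a,q)I_P(\beta P^d)+O(P^{-A}).$$

Lemma 3 with $k=0$ gives $C(a,q)\ll q^{-2N/(7d)}$. So $\mathfrak S$ converges absolutely, and the terms with $q>H$ contribute $O(P^{-1})$.

Next apply (T3). Bound the sublevel set by Lemma 1 in the first $N$ variables, with the others fixed, after covering $\operatorname{supp}w$ by unit cubes. This gives
$$I_P(\kappa),\ I(\kappa)\ll(1+|\kappa|)^{-N/(3d)}\le(1+|\kappa|)^{-2}.$$
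Also $I_P(\kappa)-I(\kappa)\ll|\kappa|/P$. Splitting the range at $|\kappa|=P^{1/3}$, we find
$$\int_{|\kappa|\le P^{1/2}}I_P(\kappa)\,d\kappa=\mathfrak J+O(P^{-1/3}).$$
Thus $\int_{\mathfrak M}S(\alpha)\,d\alpha=P^{-d}\big(\mathfrak S\mathfrak J+O(P^{-1/3})\big)$. Together with (11), this proves the asymptotic formula.

**Positivity.** The argument is the usual one [1]. The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities. By Hensel's lemma, each density is positive when $f$ has a nonsingular zero in $\mathbb Z_p^n$.

Since $I$ is integrable, the push-forward of $w(\xi)\,d\xi$ under $F$ has a continuous density, whose value at $0$ is $\mathfrak J$. By the implicit function theorem, this value is positive if $w\ge0$ is positive at a nonsingular real zero of $F$. The Theorem is proved. ∎

**Proof of the Corollary.** Let the form $F$ satisfy the hypotheses of the Theorem. Suppose we are given nonsingular zeros $x_\infty\in\mathbb R^n$ and $x_p\in\mathbb Q_p^n$ for all $p$. After scaling, $x_p\in\mathbb Z_p^n$.

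For any $M\ge1$, choose $x_0\in\mathbb Z^n$ with $x_0\equiv x_p\pmod{M\mathbb Z_p}$ for all $p\mid M$. The polynomial $f(x)=F(x_0+Mx)$ has leading form $M^dF$ and a nonsingular zero in every $\mathbb Z_p^n$. Apply the Theorem with $w\ge0$ supported near $x_\infty$ and positive there. For large $P$ we obtain an integral zero of $F$ that is congruent to $x_0$ modulo $M$ and whose direction is as close as we wish to that of $x_\infty$. In particular it is nonsingular. This gives the smooth Hasse principle and weak approximation.

Finally, $1500d^42^{54d/55}\le C\cdot1.975^d$ for an absolute constant $C$. After enlarging $C$, the degrees $d<10^5$ are covered by Birch's theorem. ∎
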